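\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Cl}{Cl}
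\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Cox rings of very general complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a very general complete intersection $X$ of high degree
and dimension at least three in a $\QQ$-factorial Mori dream space $Z$ has
a finitely generated Cox ring. This happens if and only if the irrelevant
locus of $Z$ has codimension at least $\codim(X)+2$. Degrees of at least
$2\dim(X)+1$ suffice. We also show that a very general complete
intersection surface of high degree in any normal projective variety of
Picard number at least two is never a Mori dream space, and we decide
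finite generation for blow ups along very general complete intersections
of equal high degrees. The obstruction comes from a volume function with
values in the Chow group of zero-cycles.
\end{abstract}

\maketitle

\section{Introduction}

The homogeneous coordinate ring of a toric variety, introduced by
Cox~\cite{Cox}, has a counterpart for every normal projective variety $Z$
with finitely generated divisor class group, the Cox ring
$$
\cR(Z) \ := \ \bigoplus_{\Cl(Z)} \Gamma(Z,\cO(D)).
$$
If this ring is finitely generated, one calls $Z$ a Mori dream space,
after Hu and Keel~\cite{HK}. Then $Z$ is a quotient of an open subset
$\wh Z$ of its total coordinate space $\ol Z := \Spec \cR(Z)$. The
complement of this subset is the irrelevant locus, and we set
$$
\iota(Z) \ := \ \codim_{\ol Z}(\ol Z \setminus \wh Z) \ \ge \ 2.
$$

In~\cite{Ha}, Hausen computes Cox rings by means of embeddings
$X \subseteq Z$ into toric varieties. His candidate for the total
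coordinate space of $X$ is the normalized closure in $\ol Z$ of the inverse
image of $X$. For a neat embedding into a $\QQ$-factorial $Z$, the
candidate is correct if it meets the irrelevant locus in codimension at
least two. For an intersection of $c$ ample hypersurfaces, this is
guaranteed by $\iota(Z) \ge c+2$. Jow~\cite{Jow} and
Artebani--Laface~\cite{AL} obtained corresponding Lefschetz theorems for
hypersurfaces in Mori dream spaces.

When the condition fails, the Cox ring of $X$ needs further generators,
and finitely many may be enough. This occurs in many cases of low degree,
see~\cite{Ot,HLU,DL}, and for special smooth hypersurfaces of high
degree~\cite{PIS}. Failure of finite generation has been established in
particular situations. Ottem~\cite{Ot} proves it for very general
hypersurfaces of high degree in $\PP^1 \times \PP^n$ by computing their
cones of divisors. For Calabi--Yau hypersurfaces one can use infinite
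groups of birational automorphisms~\cite{ALU}. In the introduction
of~\cite{Ot}, Ottem asks when a sufficiently ample hypersurface in a Mori
dream space is again a Mori dream space.

We answer this question for very general hypersurfaces and complete
intersections. Call a line bundle {\em $d$-positive\/} if it has the form
$d_1A_1+\dots+d_sA_s$ with $d_i \ge d$ and globally generated line bundles
$A_i$ spanning $N^1(Z)_\QQ$. Every sufficiently ample line bundle is of
this form. The main result, see Theorem~\ref{main}, says that the
sufficient condition above is also necessary.

\begin{introthm}
Let $Z$ be a $\QQ$-factorial Mori dream space, and let $X \subseteq Z$ of
dimension $n \ge 3$ be cut out by very general sections $f_1,\dots,f_c$ of
$(2n+1)$-positive line bundles. Then the following are equivalent.
\begin{enumerate}
\item The variety $X$ is a Mori dream space.
\item We have $\iota(Z) \ge c+2$.
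\item The Cox ring $\cR(X)$ is the normalization of
$\cR(Z)/\sqrt{\langle f_1,\dots,f_c\rangle}$.
\end{enumerate}
\end{introthm}

For toric $Z$, the second condition means that any $c+1$ rays of the fan
span a cone of the fan. So a hypersurface as in the theorem is a Mori
dream space exactly when any two toric prime divisors meet. The degree
bound has the right order of magnitude: by~\cite[Thm.~1.1]{Ot}, the
statement becomes false with $n$ in place of $2n+1$.

Our obstruction works in every ambient variety. In Theorem~\ref{ambient},
it leads to the following, which covers in particular all very general
surfaces cut out by $5$-positive line bundles.

\begin{introthm}
Let $Z$ be a normal projective variety of Picard number at least two, and
let $X \subsetneq Z$ of dimension $n \ge 1$ be cut out by very general
sections of $(2n+1)$-positive line bundles. If $\codim(X) \ge n-1$ holds,
then $X$ is not a Mori dream space.
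\end{introthm}

A second topic of~\cite{Ha} is the behaviour of finite generation under
modifications. Here we obtain a precise criterion for a class of very
general centers, see Theorem~\ref{blowup}.

\begin{introthm}
Let $Z$ be a $\QQ$-factorial Mori dream space. Let $Y \subseteq Z$, with
$\dim(Y) \ge 1$ and $\codim(Y) \ge 2$, be cut out by very general sections
of one $(2\dim(Y)+3)$-positive line bundle. The blow up of $Z$ along $Y$
is a Mori dream space if and only if $\iota(Z) > \codim(Y)$ holds.
\end{introthm}

Let us outline the argument for a hypersurface $X \in |L|$. It does not
require knowing any cone of divisors of $X$. We regard $X$ as a variety
over the function field of the linear system. If its Cox ring is finitely
generated, then every effective class $w$ has a semiample positive part
$P(w)$ on a birational model. Instead of the number $\vol_X(w)$, we keep
the zero-cycle $P(w)^n$ modulo rational equivalence. In high degree, such a
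zero-cycle determines a numerical class of one-cycles on $Z$. Hence
$w \mapsto P(w)^n$ is a differential one-form on $N^1(Z)_\RR$. The key
point is that this form is {\em closed}, because one-cycles on $X$ come
from two-cycles on $Z$. Integration in the direction $L$ gives, for
ample~$w$,
$$
w^{n+1} \ = \ (n+1)\int_0^\infty \vol_X(w-tL)\,dt.
$$
The sections extending to $Z$ already account for the left hand side. Thus
almost all sections on $X$ extend, and this forces $\cR(X)$ to be finite
over $\cR(Z)$.

Two ingredients have well known origins. The statement on zero-cycles is a
variant of a consequence of Nori's connectivity theorem~\cite{No}. The
numerical versions of the derivative and integral formulae for volumes are
due to Boucksom--Favre--Jonsson~\cite{BFJ} and
Lazarsfeld--Musta\c{t}\u{a}~\cite{LM}. The new step is to lift the volume to
the Chow group and to exploit the resulting symmetry.

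\tableofcontents

\section{Section rings of complete intersections}

This section fixes the setting and relates Cox rings to section rings
graded by a lattice. The ground field $\KK$ is uncountable, algebraically
closed and of characteristic zero. Line bundles are written additively,
and $N^1(Z)$ is the group of line bundles modulo numerical equivalence.
As in~\cite{Ha}, a closed subset is called {\em small\/} if its
codimension is at least two.

\begin{definition}
Let $Z$ be a normal projective variety and $d \ge 1$. A line bundle $L$ on
$Z$ is {\em $d$-positive\/} if $L \cong d_1A_1+\dots+d_sA_s$ holds with
integers $d_i \ge d$ and globally generated line bundles $A_i$ whose
classes span $N^1(Z)_\QQ$.
\end{definition}

\begin{remark}
A $d$-positive line bundle is globally generated and positive on all
curves, hence ample. Conversely, there is an $L_0$ such that $L$ is
$d$-positive whenever $L-L_0$ is nef. Indeed, Fujita's vanishing
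theorem~\cite[Thm.~1.4.35]{La} and Castelnuovo--Mumford regularity provide
an $H$ such that $H$ plus any nef line bundle is globally generated. Fix
globally generated $A_1,\dots,A_s$ spanning $N^1(Z)_\QQ$ and globally
generated representatives of the finite group $\Pic(Z)/d\Pic(Z)$. Any $L$
equals $(d+1)G+d(A_0+\dots+A_s)$ with one of these representatives $G$ and
some $A_0$. If $L_0$ is ample enough and $L-L_0$ is nef, then $A_0-H$ is
nef.
\end{remark}

\begin{construction}
\label{setup}
Let $Z$ be a normal projective variety of dimension $m=n+c$, where
$n,c \ge 1$, and let $L_1,\dots,L_c$ be $(2n+1)$-positive line bundles.
Add line bundles $L_{c+1},\dots,L_r$ such that $L_1,\dots,L_r$ span
$N^1(Z)_\QQ$. Let $\Lambda \cong \ZZ^r$ be the lattice having the symbols
$L_i$ as a basis, and $|\cdot|$ its maximum norm. Every $w \in \Lambda$
defines a line bundle, again denoted by $w$. For a normal closed
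subvariety $Y \subseteq Z$, set
$$
S(Y) \ := \ \bigoplus_{w \in \Lambda} \Gamma(Y,w),
\qquad\qquad
\wt Y \ := \ \Spec_Y \bigoplus_{w \in \Lambda} \cO_Y(w).
$$

Choose a countable algebraically closed field $k \subseteq \KK$ over which
$Z$, the $L_i$ and the decompositions of $L_1,\dots,L_c$ are defined.
Consider the affine space over $k$
$$
V \ := \ \Gamma(Z_k,L_1) \times \dots \times \Gamma(Z_k,L_c),
$$
its function field $F := k(V)$, and the {\em generic complete
intersection\/} $X_F \subseteq Z_F$. We call
$f=(f_1,\dots,f_c) \in V(\KK)$ {\em very general\/} if its coordinates are
algebraically independent over~$k$. This excludes countably many
hypersurfaces. For such an $f$, set
$$
Z_j \ := \ V(Z;f_1,\dots,f_j),
\qquad\qquad
Z = Z_0 \supseteq Z_1 \supseteq \dots \supseteq Z_c =: X.
$$
\end{construction}

The very general tuples are dense, and any two are conjugate under an
automorphism of $\KK$ over $k$. So the usual theorems on general members
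apply, and the $Z_j$ are normal and irreducible. Moreover, $f$ defines an
embedding $F \subseteq \KK$ with $S(X) = S(X_F) \otimes_F \KK$. Hence
$S(X)$ is finitely generated over $\KK$ if and only if $S(X_F)$ is so
over $F$.

\begin{lemma}
\label{basic}
Let $Y$ be one of the varieties $Z_j$.
\begin{enumerate}
\item If $Y$ is a Mori dream space, then $S(Y)$ is finitely generated.
\item If $S(Y)$ is finitely generated, then $\wt Y$ is open in
$\Spec S(Y)$ and its complement $B(Y)$ is small. All homogeneous elements
of ample degree vanish on $B(Y)$, and $B(Y)$ is the zero set of
$\Gamma(Z,L_1)$.
\item If $Z$ is a $\QQ$-factorial Mori dream space, then $B(Z)$ has
codimension $\iota(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda \colon \Lambda \to \Cl(Y)$ be the natural map. Then $S(Y)$ is
the degree zero part of $\cR(Y) \otimes \KK[\Lambda]$, where $\chi^w$ has
degree $-\lambda(w)$. This gives~(i).

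For $h \in S(Y)$ of ample degree, $\wt Y_h$ is affine with ring of
functions $S(Y)_h$. The sets $\wt Y_h$ with $h \in \Gamma(Z,L_1)$ cover
$\wt Y$. Since the normal varieties $\wt Y$ and $\Spec S(Y)$ have the same
functions, $B(Y)$ is small. This proves~(ii).

For~(iii), choose $\Lambda_1 \subseteq \Lambda$ such that
$\ker(\lambda) \oplus \Lambda_1$ has finite index in $\Lambda$. Because of
$\Cl(Z)_\QQ = N^1(Z)_\QQ$, the group $\lambda(\Lambda_1)$ has finite index
in $\Cl(Z)$. Its Veronese subalgebra $R_1$ comes with finite extensions
$R_1 \subseteq \cR(Z)$ and $R_1 \otimes \KK[\ker\lambda] \subseteq S(Z)$.
The irrelevant locus and $B(Z)$ are the inverse images of the same subset
of $\Spec R_1$, the zero set of the elements of ample degree. So their
codimensions agree.
\end{proof}

\section{Zero-cycles on the generic complete intersection}

Here we compare the cycles of $X_F$ with those of $Z$. In this section,
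$Z$ is regarded over $k$. All Chow groups have rational coefficients.

The incidence variety $\{(z,f);\ f(z)=0\} \subseteq Z \times V$ is a vector
bundle over $Z$, and its generic fiber over $V$ is $X_F$. Pulling back to
the bundle and restricting to this fiber are both surjective on Chow
groups, see~\cite[Sec.~1.8, 1.9]{Fu}. This familiar observation, compare
e.g.~\cite{Vo}, yields surjections
\begin{equation}
\label{surj}
\CH_{c+i}(Z) \ \to \ \CH_i(X_F),
\qquad
\alpha \ \mapsto \ \alpha|_X.
\end{equation}
They send the class of a subvariety $T$ to $[T_F \cap X_F]$ and commute
with intersecting with line bundles of $Z$.

\begin{proposition}
\label{pairing}
If $\alpha \in \CH_c(Z)$ satisfies $\alpha|_X=0$, then
$D_1\cdots D_c \cdot \alpha=0$ holds for all line bundles $D_1,\dots,D_c$
on $Z$. Hence every $\xi \in \CH_0(X_F)$ defines a symmetric $c$-linear
form on $\Lambda_\RR$ by
$$
\langle \xi; u_1,\dots,u_c \rangle \ := \ u_1 \cdots u_c \cdot \alpha,
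\qquad \text{where } \alpha|_X = \xi.
$$
This form satisfies $\langle \xi;L_1,\dots,L_c\rangle = \deg(\xi)$.
\end{proposition}

For smooth $Z$ and large degrees, this follows from Nori's
theorem~\cite{No}; effective bounds for that theorem were given
in~\cite{Pa}. We need singular $Z$ and the bound $2n+1$. So we give a direct
proof, combining Nori's vanishing argument with Mumford's method of taking
traces of differential forms~\cite{Mu}.

We first work on $P=\PP^{r_1}\times\dots\times\PP^{r_s}$ with the line
bundle $L=\cO(d_1,\dots,d_s)$, where $d_i \ge 2n+1$. Set $W:=\Gamma(P,L)$
and let $M$ be the kernel of $W \otimes \cO_P \to L$.

\begin{lemma}
\label{vanishing}
For $p+q \le 2n+1$, we have $H^1(P,\Omega^p_P \otimes \bigwedge^q M \otimes L)=0$.
\end{lemma}

\begin{proof}
As $\bigwedge^qM$ is a direct summand of $M^{\otimes q}$, it suffices to
treat the latter. Let $M_i$ be the analogous kernel for $\cO(d_i)$ on
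$\PP^{r_i}$. Evaluating one factor at a time, we filter $M$ with quotients
that are direct sums of copies of
$M_i \otimes \cO(d_1,\dots,d_{i-1},0,\dots,0)$. Thus
$\Omega_P^p \otimes M^{\otimes q} \otimes L$ is an iterated extension of
exterior tensor products of bundles
$$
\Omega^{p_i}_{\PP^{r_i}} \otimes M_i^{\otimes q_i} \otimes \cO(e_i),
\qquad\qquad
e_i \ \ge \ d_i \ \ge \ p_i+q_i.
$$
The bundle $M_i$ is $1$-regular by its defining sequence, and
$\Omega^{p_i}$ is $(p_i+1)$-regular by Bott's formula. Regularities of
vector bundles add under tensor products~\cite[Prop.~1.8.9]{La}. So the
displayed bundles have no higher cohomology, and the K\"unneth formula
gives the assertion.
\end{proof}

Let $N:=\dim W$, let $E:=k(W)$, and let $\omega \in \Omega^N_{E/k}$ be the
product of the differentials of linear coordinates on $W$. The
tautological section $g$ of $L$ defines a smooth hypersurface
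$Y \subseteq P_E$. We consider differential forms {\em over $k$}. In any
sheaf of such forms, $G^p$ denotes the subsheaf generated by products
having at least $p$ factors from $\Omega^1_P$.

The universal hypersurface in $P \times W$ is the total space of $M$, which
has rank $N-1$. Therefore
$$
\Omega^N_{Y/k} \ = \ G^1,
\qquad\qquad
\Omega^N_{Y/k}/G^2 \ \cong \ (\Omega^1_P \otimes L)|_Y.
$$
To describe the isomorphism, trivialize $L$ locally and split
$dg=d'g+d''g$ into the parts along $P$ and $W$. Choose an $(N-1)$-form
$\beta$ along $W$ with $d''g \wedge \beta = \omega$. Then
$\psi \in \Omega^1_P$ corresponds to $\psi \wedge \beta$.

\begin{lemma}
\label{forms}
For every line bundle $D$ on $P$, there is a section
$\eta \in \Gamma(Y,\Omega^N_{Y/k}/G^{n+2})$ whose reduction $\psi$ modulo
$G^2$ is sent to $c_1(D)$ by the connecting map of the following sequence
on $P_E$:
$$
0 \ \to \ \Omega^1_P \ \stackrel{g}{\longrightarrow} \
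\Omega^1_P \otimes L \ \to \ (\Omega^1_P \otimes L)|_Y \ \to \ 0.
$$
\end{lemma}

\begin{proof}
Since the universal hypersurface is smooth over $P$, the residue sequence
is exact on each quotient $G^p/G^{p+1}$. We obtain an exact sequence
\begin{equation}
\label{residue}
0 \to \Omega^{N+1}_{P_E/k}/G^{n+2}
\to \Omega^{N+1}_{P_E/k}(\log Y)/G^{n+2}
\to \Omega^N_{Y/k}/G^{n+2} \to 0.
\end{equation}
Modulo $G^2$, and up to sign, this is the sequence of the statement.

Set $\cQ := \Omega^1_{P_E/k}(\log Y)/\Omega^1_P$. Its dual consists of
the vector fields along $W$ tangent to $Y$, that is, of the local sections
of $W \otimes \cO$ whose value in $L$ is a multiple of~$g$. Hence $\cQ$ is
locally free of rank $N$, we have $\det \cQ \cong L$, and there is an exact
sequence $0 \to M \to \cQ^* \to \cO \to 0$. The middle term
of~\eqref{residue} has the graded pieces
$$
\Omega^p_P \otimes {\textstyle\bigwedge^{N+1-p}}\cQ
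\ \cong \
\Omega^p_P \otimes {\textstyle\bigwedge^{p-1}}\cQ^* \otimes L,
\qquad 1 \le p \le n+1.
$$
Here $\bigwedge^{p-1}\cQ^*$ is filtered with quotients $\bigwedge^{p-1}M$
and $\bigwedge^{p-2}M$. By Lemma~\ref{vanishing}, the middle term
of~\eqref{residue} has vanishing $H^1$. So $c_1(D)\wedge\omega$ lies in the
image of the connecting map, and a preimage is, up to sign, the desired
$\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pairing}]
Only the first assertion needs a proof. The decomposition of $L_j$ gives a
morphism $Z \to P_j$ to a product of projective spaces, under which $L_j$
is the pullback of a line bundle with all degrees at least $2n+1$. By
multilinearity, we may assume that $D_j$ is pulled back from $P_j$ as
well. Let $W_j$, $N_j$, $\omega_j$, $g_j$, $\beta_j$, $Y_j$ be the data
attached to $P_j$, and let $\eta_j$, $\psi_j$ be provided by
Lemma~\ref{forms} for $D_j$. From now on we write
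$$
W := \prod W_j, \qquad E := k(W), \qquad N := \sum N_j, \qquad
\omega := \omega_1 \wedge \dots \wedge \omega_c,
$$
and we set $X_E := V(Z_E;g_1,\dots,g_c)$. For a subvariety $T \subseteq Z$
of dimension $c$, Bertini's theorem says that $T_E \cap X_E$ is a
transversal intersection inside the smooth locus of $T_E$.

\smallskip
{\em Step 1: the class $\alpha$ restricts to zero in $\CH_0(X_E)$.}
Set $E' := k(W \times V)$, and let $f_j$ be the tautological sections given
by $V$. The sections $g_j+tf_j$ define a scheme over the discrete valuation
ring $E'[t]_{\langle t\rangle}$. Its generic fiber is a base change of
$X_F$ and its special fiber is a base change of $X_E$. By transversality,
its intersection with any $T$ as above is finite and \'etale over the base.
So the specialization map~\cite[Sec.~20.3]{Fu} respects the restrictions
of $\alpha$. The claim follows, because field extensions are injective on
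rational Chow groups.

\smallskip
{\em Step 2: multiplying the forms.}
Let $C$ be a smooth integral $E$-scheme with an $E$-morphism to $X_E$. Lift
the $\eta_j$ locally to $\Omega^{N_j}_{Y_j/k}$, pull them back to $C$ and
multiply them. Each factor lies in $G^1$ and is determined modulo
$G^{n+2}$. So the product is determined up to terms containing
$(n+2)+(c-1)=m+1$ one-forms pulled back from $Z$. These terms vanish at the
generic point of $C$, because the residue fields of $Z$ have transcendence
degree at most $m$ over $k$. As $\Omega^N_{C/k}$ is locally free, they
vanish everywhere. We obtain forms
$\eta_C \in \Gamma(C,\Omega^N_{C/k})$, compatible with pullback. For a
closed point $y \in X_E$, the space $\Omega^N_{E(y)/k}$ has the basis
$\omega$, and we define
$$
\tau(y) \ := \ \Tr_{E(y)/E}(\eta_y/\omega) \ \in \ E.
$$

{\em Step 3: the map $\tau$ respects rational equivalence.}
Let $C$ be the normalization of an integral curve in $X_E$ and
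$h \in E(C)^*$. There is a rational one-form $\vartheta$ on $C$ over $E$
with
$$
\frac{dh}{h} \wedge \eta_C \ = \ \vartheta \wedge \omega.
$$
Near a point $y \in C$ with uniformizer $x$, write
$\eta_C = a\omega + dx \wedge \eta'$ with $a$ and $\eta'$ regular. Then
$\eta_y=a(y)\omega$ holds, and $\vartheta$ has the residue
$\operatorname{ord}_y(h)\,a(y)$ at $y$. The residue theorem gives
$\tau(\operatorname{div} h)=0$. Thus we have a linear map
$\tau \colon \CH_0(X_E) \to E$.

\smallskip
{\em Step 4: evaluating $\tau$.}
We show that $\tau[T_E \cap X_E] = \pm D_1\cdots D_c\cdot T$ holds for every
$c$-dimensional subvariety $T \subseteq Z$, with a sign independent of
$T$. Together with Step~1, this finishes the proof.

Replace $T$ with a resolution of singularities. Then
$T_j := V(T_E;g_1,\dots,g_j)$ is smooth of dimension $c-j$ over $E$, and
$T_c$ is the intersection in question. Products of $c+1$ one-forms from $T$
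vanish, so only the $\psi_j$ contribute to $\eta_y$ for $y \in T_c$. On
$T_c$ we have $d''g_j=-d'g_j$, and therefore
$$
\eta_y = \bigwedge_j (\psi_j \wedge \beta_j),
\qquad
\omega = \pm \bigwedge_j (d'g_j \wedge \beta_j),
\qquad
\frac{\eta_y}{\omega} =
\pm\frac{\psi_1\wedge\dots\wedge\psi_c}{d'g_1\wedge\dots\wedge d'g_c}(y).
$$
By adjunction, $\Omega^c_T \otimes L_1 \otimes\dots\otimes L_j$ restricts
to the canonical sheaf $K_j$ of $T_j$ over $E$. Consider the classes
$$
b_j \ := \ \psi_1 \wedge\dots\wedge \psi_j \wedge
c_1(D_{j+1}) \wedge\dots\wedge c_1(D_c)
\ \in \ H^{c-j}(T_j,K_j).
$$
By Lemma~\ref{forms}, the connecting map of
$0 \to K_{j-1} \to K_{j-1} \otimes L_j \to K_j \to 0$ sends $b_j$ to
$\pm b_{j-1}$. Up to sign, it commutes with the trace maps of Serre
duality. The trace of $b_c$ is $\pm\tau[T_c]$ by the formula above, and the
trace of $b_0$ is $\pm D_1 \cdots D_c \cdot T$. All signs depend only on
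$c$ and the $N_j$.
\end{proof}

\section{Volumes}

We now show that finite generation of $S(X)$ forces almost all sections to
extend from $Z_j$ to $Z_{j-1}$. The variety $Z$ of
Construction~\ref{setup} is still arbitrary. Set
\begin{gather*}
\delta_j(w) := \dim\coker\bigl(\Gamma(Z_{j-1},w)\to\Gamma(Z_j,w)\bigr),
\qquad
\Delta_j(w) := \sum_{l \ge 0}\delta_j(w-lL_j),
\\
v_j(w) := \frac{\vol_{Z_j}(w)}{(m-j)!},
\qquad
(I_j\varphi)(w) := \int_0^\infty \varphi(w-tL_j)\,dt.
\end{gather*}
The $v_j$ are continuous homogeneous functions on $\Lambda_\RR$,
see~\cite[Sec.~2.2.C]{La}. The classes effective on $Z_j$ lie in the half
space $w \cdot L_1^{m-j-1}\cdot Z_j \ge 0$, which has $L_1,\dots,L_c$ in its
interior. Hence all sums and integrals of this kind occurring below run
over ranges of length $O(|w|)$.

\begin{theorem}
\label{volumes}
Suppose that $S(X)$ is finitely generated. Then, for $1 \le j \le c$, we
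have $v_{j-1}=I_jv_j$ on $\Lambda_\RR$ and $\Delta_j(w)=o(|w|^{m-j+1})$ on
$\Lambda$.
\end{theorem}

For the rest of the section, assume that $S(X)$, and hence $S(X_F)$, is
finitely generated. Let $\cE \subseteq \Lambda_\RR$ be its weight cone.
This is a rational polyhedral cone whose interior consists of the classes
that are big on $X$.

The first step is a piecewise linear Zariski decomposition. It is standard,
compare~\cite{HK} and~\cite[Sec.~4]{ELMNP}. We include the proof, since we
need it over $F$ and with identities in the Chow group.

\begin{lemma}
\label{zariski}
There are a rational simplicial fan $\Sigma$ with support $\cE$, a
birational morphism $\pi \colon X' \to X_F$ from a normal projective
$F$-variety, and effective $\QQ$-Cartier divisors $N(w)$ on $X'$ for
$w \in \cE \cap \Lambda_\QQ$, depending linearly on $w$ on each cone
of~$\Sigma$, such that $P(w):=\pi^*w-N(w)$ has the following properties.
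\begin{enumerate}
\item For sufficiently divisible $e$, the system $|e\pi^*w|$ has fixed part
$eN(w)$, and $|eP(w)|$ is base point free.
\item If $w$ lies in the boundary of $\cE$, then $P(w)^n=0$ holds in
$\CH_0(X')$.
\item If $w$ lies in the interior of $\cE$, then $P(w)^{n-1}\cdot C=0$
holds in $\CH_0(X')$ for every prime component $C$ of $N(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take nonzero homogeneous generators $s_i$ of $S(X_F)$, of degrees $w_i$.
Choose $\Sigma$ such that every cone generated by some of the $w_i$ is a
union of cones of $\Sigma$. For a divisorial valuation $\nu$ and
$w \in \cE$, set
$$
\nu(w) \ := \ \min\Bigl\{\sum a_i\nu(s_i);\ a_i \ge 0,\ \sum a_iw_i=w\Bigr\}.
$$
The graph of this function consists of the lower faces of the cone
generated by $(0,1)$ and the $(w_i,\nu(s_i))$. So the function is linear on
the cones of $\Sigma$. Every section of degree $w$ has order at least
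$\nu(w)$, and this bound is attained if the polyhedron of the $(a_i)$ has
integral vertices.

On each ray of $\Sigma$, choose a lattice vector $u \ne 0$ for which the
vertices are integral. Let $X'$ be the normalized blow up of the product of
the base ideals of these $u$. Let $N(u)$ be the Cartier divisor defined by
the base ideal of $u$, and extend linearly on the cones. Then $N(w)$ has
multiplicity $\nu(w)$ along each prime divisor $\nu$ of $X'$. Moreover,
$P(w)$ is a nonnegative combination of the base point free classes $P(u)$.
This proves~(i).

If $w$ is not big, then $|eP(w)|$ maps $X'$ onto a variety of dimension
less than $n$. So $n$ general members have empty intersection, which
gives~(ii).

If $w$ is big, then $eP(w)=\varphi^*H$ holds with a birational morphism
$\varphi \colon X' \to X''$ onto a normal variety and an ample $H$. Suppose
that $\varphi$ does not contract $C$. Then $\varphi_*\cO(C)$ is strictly
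larger than $\cO_{X''}$, and thus $h^0(leP(w)+C)>h^0(leP(w))$ for large
$l$. This contradicts~(i). Hence $\dim\varphi(C)\le n-2$, and $n-1$ general
members of $|eP(w)|$ have no common point on $C$. This gives~(iii).
\end{proof}

\begin{construction}
For $w \in \cE \cap \Lambda_\QQ$, we define the {\em volume cycle\/} and,
using Proposition~\ref{pairing}, a symmetric $c$-linear form on
$\Lambda_\RR$:
$$
\Vol(w) := \pi_*\bigl(P(w)^n\bigr) \in \CH_0(X_F),
\qquad
\Theta(w)[u_1,\dots,u_c] := \langle\Vol(w);u_1,\dots,u_c\rangle.
$$
On each cone of $\Sigma$, the map $\Theta$ is a homogeneous polynomial of
degree $n$ in $w$. By Lemma~\ref{zariski}~(ii), it vanishes on the boundary
of $\cE$. Setting $\Theta:=0$ outside $\cE$, we thus obtain a continuous
map on the whole of $\Lambda_\RR$.
\end{construction}

\begin{proposition}
\label{potential}
On the interior of each maximal cone of $\Sigma$, the derivative
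$(\partial_{u_0}\Theta)(w)[u_1,\dots,u_c]$ is symmetric in
$u_0,\dots,u_c$. Moreover, if $w \in \Lambda_\RR$ is ample on $Z$, then
$$
v_0(w) \ = \ (I_1\cdots I_c\,v_c)(w).
$$
\end{proposition}

\begin{proof}
Let $\sigma \in \Sigma$ be maximal and $N_\sigma$ the linear extension of
$N|_\sigma$. It suffices to treat rational $w \in \sigma^\circ$ and rational
$u_i$. The support of $N(w)$ contains that of $N(u)$ for each ray generator
$u$ of $\sigma$, and hence that of $N_\sigma(u_0)$. So
Lemma~\ref{zariski}~(iii) and the projection formula give
$$
\partial_{u_0}\Vol(w)
\ = \ n\,\pi_*\bigl((\pi^*u_0-N_\sigma(u_0))\cdot P(w)^{n-1}\bigr)
\ = \ n\,u_0\cdot\pi_*\bigl(P(w)^{n-1}\bigr).
$$
By~\eqref{surj}, we have $\pi_*(P(w)^{n-1})=\gamma|_X$ with some
$\gamma \in \CH_{c+1}(Z)$. The symmetry now follows from
$$
(\partial_{u_0}\Theta)(w)[u_1,\dots,u_c] \ = \ n\,u_0u_1\cdots u_c\cdot\gamma.
$$

For the second assertion, consider the continuous functions
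$$
\Phi_j(w) \ := \ \frac{1}{(m-j)!}\,
\Theta(w)[L_1,\dots,L_j,w,\dots,w],
\qquad 0 \le j \le c.
$$
On the interior of a maximal cone, symmetry and Euler's identity yield
\begin{align*}
(\partial_{L_j}\Theta)(w)[L_1,\dots,L_{j-1},w,\dots,w]
& = (\partial_w\Theta)(w)[L_1,\dots,L_j,w,\dots,w] \\
& = n\,\Theta(w)[L_1,\dots,L_j,w,\dots,w].
\end{align*}
In $\Phi_{j-1}$, the vector $w$ also fills $c-j+1$ arguments of the form.
Because of $n+c-j+1=m-j+1$, the product rule gives
$\partial_{L_j}\Phi_{j-1}=\Phi_j$. Outside $\cE$, both sides vanish. For
general $w$, the half line $w-\RR_{\ge0}L_j$ crosses the walls of $\Sigma$
finitely often and eventually lies outside $\cE$. Hence
$\Phi_{j-1}(w)=(I_j\Phi_j)(w)$ holds for general $w$, and by continuity for
all $w$.

It remains to identify the two ends. The degree of $\Vol(w)$ is
$\vol_X(w)$, so $\Phi_c=v_c$. For rational ample $w$, we have $N(w)=0$ and
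$\Vol(w)=(w^n\cdot[Z])|_X$. This means $\Phi_0(w)=w^m/m!=v_0(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{volumes}]
We use the following standard estimate on $\Lambda$:
\begin{equation}
\label{uniform}
h^0(Z_j,w) \ = \ v_j(w)+o(|w|^{m-j}).
\end{equation}
Along the multiples of a fixed vector, it holds because the volume is a
limit~\cite[Ex.~11.4.7]{La}. To see uniformity, write each $L_i$ as a
difference of very ample divisors on $Z_j$. The restriction sequences show
that adding $L_i$ to $w$ changes $h^0$ by $O(|w|^{m-j-1})$. Now, given
$\varepsilon>0$, there are finitely many lattice vectors such that every
large $w$ is within distance $\varepsilon|w|$ of a multiple of one of them.
This gives~\eqref{uniform}.

The kernel of the restriction map in degree $w$ is $\Gamma(Z_{j-1},w-L_j)$.
Summing up, and applying~\eqref{uniform}, we obtain
\begin{equation}
\label{telescope}
\Delta_j(w)
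\ = \ \sum_{l\ge0}h^0(Z_j,w-lL_j)-h^0(Z_{j-1},w)
\ = \ \gamma_j(w)+o(|w|^{m-j+1}),
\end{equation}
where $\gamma_j:=I_jv_j-v_{j-1}$. The function $\Delta_j$ is nonnegative and
nondecreasing in the direction $L_j$. So the same holds for the continuous
homogeneous function $\gamma_j$. Now consider the identity
$$
I_1\cdots I_c\,v_c-v_0
\ = \
\gamma_1+I_1\gamma_2+\dots+I_1\cdots I_{c-1}\gamma_c.
$$
Each summand on the right is nonnegative and nondecreasing in the
direction~$L_1$. By Proposition~\ref{potential}, the sum vanishes on ample
classes. For any $w$, the class $w+tL_1$ is ample for large $t$. Thus all
summands vanish identically, and so do the~$\gamma_j$. In view
of~\eqref{telescope}, this proves both assertions.
\end{proof}

\section{Finite generation}

In this section we derive the two main results from Theorem~\ref{volumes}.
The notation is that of Construction~\ref{setup}.

\begin{theorem}
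\label{main}
Let $Z$ be a $\QQ$-factorial Mori dream space. Then the following are
equivalent.
\begin{enumerate}
\item The ring $S(X)$ is finitely generated.
\item We have $\iota(Z)\ge c+2$.
\end{enumerate}
Suppose that $\Cl(Z)\to\Cl(X)$ is an isomorphism, which always holds for
$n\ge3$. Then these conditions are also equivalent to each of the
following.
\begin{enumerate}
\setcounter{enumi}{2}
\item The variety $X$ is a Mori dream space.
\item The normalization of $V(\ol Z;f_1,\dots,f_c)$ is the total coordinate
space of $X$.
\end{enumerate}
If {\rm(iv)} holds and $\cR(Z)$ is Cohen--Macaulay, then
$\cR(X)=\cR(Z)/\langle f_1,\dots,f_c\rangle$.
\end{theorem}

The passage from asymptotic surjectivity to finiteness rests on an
elementary count.

\begin{lemma}
\label{finite}
Let $A\subseteq A'$ be $\Lambda$-graded integral $\KK$-algebras with the
same field of fractions, where $A$ is finitely generated of dimension $b$.
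Suppose that
$$
\sum_{|w|\le t}\dim(A'_w/A_w) \ = \ o(t^b).
$$
Then $A'$ is a finite $A$-module.
\end{lemma}

\begin{proof}
Otherwise $A'$ is not contained in the normalization $A^\nu$ of $A$. So some
homogeneous $s\in A'$ has a pole along a height one prime
$\mathfrak p\subseteq A^\nu$. The image of $A$ in $A^\nu/\mathfrak p$ has
dimension $b-1$. Hence we find homogeneous $y_1,\dots,y_{b-1}\in A$ that are
algebraically independent modulo $\mathfrak p$. Every nonzero polynomial in
the $y_i$ has order zero at $\mathfrak p$. Therefore every nontrivial
linear combination of the monomials
$$
s^ly_1^{a_1}\cdots y_{b-1}^{a_{b-1}},
\qquad l\ge1,\ a_i\ge0,
$$
has a pole at $\mathfrak p$. So these homogeneous elements are linearly
independent modulo~$A$. For some $\varepsilon>0$ and all large $t$, at
least $\varepsilon t^b$ of them have a degree of norm at most $t$, a
contradiction.
\end{proof}

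\begin{proof}[Proof of Theorem~\ref{main}]
Assume~(i). We show by induction on $j$ that $S(Z_j)$ is finitely generated
and $\dim B(Z_j)=\dim B(Z)$ holds. For $j=0$, use Lemma~\ref{basic}~(i).
For the step from $j-1$ to $j$, consider
$$
A \ := \ S(Z_{j-1})/\langle f_j\rangle \ \subseteq \ S(Z_j) \ =: \ A'.
$$
The domain $A$ is finitely generated of dimension $m-j+r$. If
$h\in\Gamma(Z,L_1)$ is nonzero on $Z_j$, then $A_h=A'_h$ holds, because
$(\wt Z_j)_h$ is closed in the affine variety $(\wt Z_{j-1})_h$. The lattice
points with $|w|\le t$ lie on $O(t^{r-1})$ lines of direction $L_j$. So
Theorem~\ref{volumes} gives
$$
\sum_{|w|\le t}\delta_j(w)
\ = \ O(t^{r-1})\cdot o(t^{m-j+1})
\ = \ o(t^{m-j+r}).
$$
By Lemma~\ref{finite}, we have a finite surjection from $\Spec A'$ onto the
hypersurface $V(f_j)$ of $\Spec S(Z_{j-1})$. By Lemma~\ref{basic}~(ii), this
hypersurface contains $B(Z_{j-1})$, and the inverse image of $B(Z_{j-1})$
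is $B(Z_j)$. This completes the induction. We conclude from
Lemma~\ref{basic} that
$$
\iota(Z)-c \ = \ \codim B(X) \ \ge \ 2.
$$

The remaining implications follow the argument of~\cite[Cor.~2.7]{Ha}, see
also~\cite{Jow,AL}. Assume~(ii). Every component of the zero set of
$f_1,\dots,f_c$ in $\Spec S(Z)$ has codimension at most $c$. So this zero
set contains the normal variety $\wt X$ as an open subset with small
complement. Hence $S(X)=\Gamma(\wt X,\cO)$ is the ring of its
normalization, which gives~(i).

Next we consider class groups. By~\cite[Thm.~1]{RS}, restriction to a
general member of an ample base point free linear system on a normal
projective variety of dimension at least four is an isomorphism on divisor
class groups. For $n\ge3$, this applies to each $Z_j\subseteq Z_{j-1}$.

Now let $\Cl(Z)\to\Cl(X)$ be an isomorphism. Consider the quotient map
$p\colon\wh Z\to Z$ and $\wh X:=p^{-1}(X)$, which is normal by Bertini's
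theorem. The singular locus of $Z$ meets $X$ in a small set. As $Z$ is
$\QQ$-factorial, $p$ is equidimensional, so the inverse image of this set
is small in $\wh X$. Under these conditions, $p_*\cO_{\wh X}$ is the Cox
sheaf of $X$, see~\cite[Prop.~1.2]{HLU}. Thus $\cR(X)=\Gamma(\wh X,\cO)$.
If~(ii) holds, then $\wh X$ has small complement in
$V(\ol Z;f_1,\dots,f_c)$, and we obtain~(iv). Clearly (iv) implies~(iii),
and (iii) implies~(i) by Lemma~\ref{basic}. The last assertion follows
from~(ii) and Serre's normality criterion.
\end{proof}

We turn to arbitrary ambient varieties. Recall from~\cite{Ku} the asymptotic
cohomological functions
$$
\wh h^i(D) \ := \ \limsup_{l\to\infty}\frac{h^i(Z,lD)}{l^m/m!}.
$$
They extend to continuous homogeneous functions on $N^1(Z)_\RR$ and satisfy
the duality $\wh h^i(D)=\wh h^{m-i}(-D)$. By the main theorem
of~\cite{dFKL}, a line bundle is ample if all $\wh h^i$ with $i>0$ vanish
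near its class.

\begin{theorem}
\label{ambient}
Let $Z$ be any normal projective variety. Suppose that $S(X)$ is finitely
generated, for example that $X$ is a Mori dream space.
\begin{enumerate}
\item The functions $\wh h^1,\dots,\wh h^c$ vanish identically on
$N^1(Z)_\RR$.
\item If $c\ge n-1$ holds, then $Z$ has Picard number one.
\item Every morphism from $Z$ to a projective variety with all fibers of
dimension at most $c$ is finite.
\end{enumerate}
\end{theorem}

\begin{proof}
For~(i), we show by descending induction on $j$ that
$$
h^i(Z_j,w) \ = \ o(|w|^{m-j})
\qquad\text{for } 1\le i\le c-j.
$$
For $j=c$, there is nothing to prove. The restriction sequence for
$Z_j\subseteq Z_{j-1}$ yields
$$
h^i(Z_{j-1},w-L_j)-h^i(Z_{j-1},w)
\ \le \
\begin{cases}
\delta_j(w) & i=1,\\
h^{i-1}(Z_j,w) & i\ge2.
\end{cases}
$$
By Fujita's vanishing theorem, $w+lL_j$ has no higher cohomology on
$Z_{j-1}$ for some $l=O(|w|)$. Add the inequalities for
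$w+L_j,\dots,w+lL_j$. For $i=1$, we obtain
$h^1(Z_{j-1},w)\le\Delta_j(w+lL_j)$, and Theorem~\ref{volumes} applies. For
$2\le i\le c-j+1$, the induction hypothesis applies.

Suppose $c\ge n-1$. For $0<i<m$, we then have $i\le c$ or $m-i\le c$. By~(i)
and duality, all these $\wh h^i$ vanish. If neither $D$ nor $-D$ is
pseudoeffective, then also $\wh h^0(D)$ and $\wh h^m(D)$ vanish, and
Riemann--Roch gives $D^m=0$. If the Picard number is at least two, such
classes form a nonempty open subset of $N^1(Z)_\RR$, since the
pseudoeffective cone is closed and pointed. But the polynomial $D^m$ is
nonzero. This proves~(ii).

For~(iii), let $D$ be the pullback of an ample line bundle. By the Leray
spectral sequence, $D$ is $c$-ample, i.e., its high multiples kill the
cohomology of any coherent sheaf in degrees above $c$. This is an open
condition in $N^1(Z)_\RR$ by~\cite[Thm.~8.3]{To}. Together with~(i), we see
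that all $\wh h^i$ with $i>0$ vanish near $D$. So $D$ is ample and the
morphism is finite.
\end{proof}

\begin{remark}
The inequality in~(ii) is sharp: for $n\ge3$, the variety
$\PP^{n-1}\times\PP^{n-1}$ has $\iota=n$, and Theorem~\ref{main} applies
with $c=n-2$. Two points are left open. We do not know the optimal degree
bound in Theorem~\ref{main}; for $n \ge 3$ it lies between $n+1$ and $2n+1$.
Also, Theorem~\ref{ambient} does not assert that $Z$ itself is a Mori dream
space.
\end{remark}

\section{Blowing up a complete intersection}

The blow up along the base locus of a linear system is fibered in complete
intersections. This allows us to apply the preceding results to
modifications.

Let $Z$ be a normal projective variety of dimension $n+c$, where $n\ge2$
and $c\ge1$. Let $f_0,\dots,f_c$ be very general sections of a
$(2n+1)$-positive line bundle $L$. Their zero set $Y$ is normal and
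irreducible of dimension $n-1$. The blow up
$Z'\subseteq Z\times\PP^c$ along $Y$ is defined by $u_if_j=u_jf_i$, where
the $u_i$ are the coordinates of $\PP^c$. It is normal, because its
exceptional divisor $E=Y\times\PP^c$ is a normal Cartier divisor. We have
$\Cl(Z')=\Cl(Z)\oplus\ZZ E$.

\begin{theorem}
\label{blowup}
In the above setting, the following holds.
\begin{enumerate}
\item Let $Z$ be a $\QQ$-factorial Mori dream space. Then $Z'$ is a Mori
dream space if and only if $\iota(Z)>\codim(Y)$. In this case, $\cR(Z')$ is
the normalization of $\cR(Z)[t,f_0/t,\dots,f_c/t]$.
\item If $Z$ has Picard number at least two and $\dim(Y)<\codim(Y)$, then
$Z'$ is not a Mori dream space.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z'$ be a Mori dream space, and take $\Lambda$ as in
Construction~\ref{setup} with $L_1=\dots=L_c=L$. As in
Lemma~\ref{basic}~(i), the ring
$$
\bigoplus_{w\in\Lambda,\ l\in\ZZ}\Gamma(Z',w+l(L-E))
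$$
is finitely generated. Invert $u_0$, pass to the part with $l=0$, and
extend scalars from $\KK[t_1,\dots,t_c]$ to $\KK(t_1,\dots,t_c)$, where
$t_i:=u_i/u_0$. We obtain that the section ring of the generic fiber of
$Z'\to\PP^c$ is finitely generated. This fiber is cut out by the sections
$f_i-t_if_0$, whose coordinates are algebraically independent over $k$. So
Theorems~\ref{main} and~\ref{ambient} apply over the algebraic closure of
$\KK(t_1,\dots,t_c)$. They give the necessity in~(i) and assertion~(ii).

For the sufficiency in~(i), we use the description of $\cR(Z')$ as a
saturated Rees algebra, compare~\cite{HKL}. It is the subring of
$\cR(Z)[t^{\pm1}]$ spanned by the $ht^{-l}$, where $l\in\ZZ$ and $h$ is
homogeneous of order at least $l$ at the generic point of $Y$. It contains
$A:=\cR(Z)[t,f_0/t,\dots,f_c/t]$. Cox rings are normal, so it suffices to
show that each $ht^{-l}$ lies in the normalization $A^\nu$.

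Set $\ol Y:=V(\ol Z;f_0,\dots,f_c)$. Because of $\iota(Z)>c+1$, every
component of $\ol Y$ meets $\wh Z$. It therefore has codimension $c+1$ and
dominates $Y$. A prime divisor of $t$ in $\Spec A^\nu$ has dimension
$\dim\ol Z$ and maps finitely to $\ol Y\times\KK^{c+1}$. So it dominates a
component of $\ol Y$. At the generic point of this component, $h$ lies in
$\langle f_0,\dots,f_c\rangle^l$. Since $t$ divides all $f_i$ in $A$, the
function $ht^{-l}$ has no pole along the divisor. It has no other poles,
and thus lies in $A^\nu$.
\end{proof}

\section{Example: toric ambient varieties}

For a toric ambient variety, the criterion can be read off from the fan.
Let $Z$ be the toric variety of a projective simplicial fan $\Sigma$, with
Cox ring $\KK[T_1,\dots,T_q]$. The fan is called {\em $e$-neighborly\/} if
any $e$ of its rays span a cone of $\Sigma$. The components of the
irrelevant locus are the coordinate subspaces given by the minimal sets of
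rays not spanning a cone. So $\Sigma$ is $e$-neighborly if and only if
$\iota(Z)>e$, as noted in~\cite{Jow}. Theorem~\ref{main} takes the
following form.

\begin{corollary}
\label{toric}
Let $X\subseteq Z$ be as in Construction~\ref{setup}, with $n\ge3$. Then $X$
is a Mori dream space if and only if $\Sigma$ is $(c+1)$-neighborly. In this
case,
$$
\cR(X) \ = \ \KK[T_1,\dots,T_q]/\langle f_1,\dots,f_c\rangle.
$$
\end{corollary}

This applies to the toric morphisms $Z_1\to Z_0$ underlying the ambient
modifications of~\cite{Ha}. Let $\Sigma_1$ be the stellar subdivision of a
projective simplicial fan $\Sigma_0$ at a vector in the relative interior
of a cone $\sigma_0\in\Sigma_0$ with $\dim\sigma_0\ge2$. From now on, $Z_0$
and $Z_1$ denote the associated toric varieties.

\begin{corollary}
Let $X_1\subseteq Z_1$ be a very general hypersurface of dimension $n\ge3$
with $(2n+1)$-positive class. Then $X_1$ is a Mori dream space if and only
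if $\Sigma_0$ is $2$-neighborly, $\dim\sigma_0\ge3$ holds, and every ray of
$\Sigma_0$ lies in a cone of $\Sigma_0$ containing $\sigma_0$.
\end{corollary}

\begin{proof}
Two old rays span a cone of $\Sigma_1$ if and only if they span a cone of
$\Sigma_0$ other than $\sigma_0$. An old ray and the new one span a cone of
$\Sigma_1$ if and only if the old ray lies in a cone of $\Sigma_0$
containing $\sigma_0$. Now apply Corollary~\ref{toric}.
\end{proof}

We conclude with a threefold for which the failure of finite generation
cannot be seen from its nef divisors.

\begin{example}
Let $v_1,v_2,v_4,v_5$ be a basis of $\ZZ^4$, and set
$$
v_3 \ := \ -v_1-v_2,
\qquad\qquad
v_6 \ := \ v_1+v_2-v_4-v_5.
$$
Let $\Sigma_0$ be the fan whose maximal cones are generated by two of
$v_1,v_2,v_3$ and two of $v_4,v_5,v_6$. Then $Z_0$ is a $\PP^2$-bundle over
$\PP^2$, and $\Sigma_0$ is $2$-neighborly. Subdivide at
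$$
v_7 \ := \ v_3+v_4+v_5 \ = \ -v_6.
$$
The resulting smooth fourfold $Z_1$ has the primitive relations
\begin{gather*}
v_3+v_4+v_5=v_7,\qquad
v_4+v_5+v_6=v_1+v_2,\qquad
v_1+v_2+v_7=v_4+v_5,
\\
v_1+v_2+v_3=0,\qquad
v_6+v_7=0.
\end{gather*}
They generate the cone of curves of $Z_1$, see~\cite{Ba}, and the last two
are sums of two of the first three. The first three are the classes of
lines in three projective planes, namely the orbit closures of
$\cone(v_1,v_7)$, $\cone(v_1,v_2)$ and $\cone(v_4,v_5)$.

Let $X_1\subseteq Z_1$ be a very general hypersurface with $7$-positive
class. This smooth threefold meets each of the three planes in a curve.
Hence $X_1$ and $Z_1$ have the same Picard group and the same simplicial
nef cone, and every nef line bundle on $X_1$ is globally generated. But
$v_6$ and $v_7$ do not span a cone of $\Sigma_1$. By Corollary~\ref{toric},
the Cox ring of $X_1$ is not finitely generated.
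\end{example}

\end{document}
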